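# Deformations of uniruled divisors beyond the Hodge locus and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lehn, Mongardi and Pacienza proved that a uniruled divisor on a primitive symplectic variety deforms along the Hodge locus of its ruling. We show that for $b_2\ge 6$ it deforms, after adding components, in every polarized locally trivial family. We also bound the speed at which such divisors move in terms of the degree of their rulings. As applications, we find ample uniruled divisors on all projective members of a deformation type with $b_2\geq 5$ that contains one uniruled divisor, and we prove that uniruled divisors are dense in the Euclidean topology on every projective irreducible symplectic manifold with $b_2\ge 8$.

## 1. Introduction

Uniruled divisors on symplectic varieties are the analog of rational curves on K3 surfaces. They are usually constructed on a special variety and then deformed. The basic tool is [LMP, Theorem 1.1], which extends [AV15, CMP] to singular varieties: rational curves covering a divisor of a primitive symplectic variety $X$ deform, and keep covering a divisor, over the Hodge locus of their class in $\mathrm{Def}^{\rm lt}(X)$.

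That theorem reaches only one hypersurface of the deformation space. It also says nothing about the position of the deformed divisor, so infinitely many divisors might specialize into a single one. We address both points.

Let $(X,H)$ be a polarized primitive symplectic variety and $\mathcal X\to B$ its universal polarized locally trivial deformation. A *ruled family* is a reduced divisor $\mathcal D\subset\mathcal X$ all of whose fibers over $B$ are non-empty unions of uniruled prime divisors.

**Theorem 1.1.** *If $b_2(X)\ge 6$, every uniruled prime divisor of $X$ is contained in an irreducible ruled family over $B$.*

There is no condition on the class of the divisor. This is the regeneration principle of Mongardi and Pacienza [MP], modeled on [CGL]. They prove it for manifolds under an additional hypothesis, which they verify for the $K3^{[n]}$ and Kummer types.

**Theorem 1.2.** *Suppose that $X$ has terminal singularities, and fix a distance on $\mathcal X$. For every $\varepsilon>0$ there is $c>0$ with the following property. If $\mathcal D$ is a ruled family whose ruling curves have $H$-degree at most $d$, then $\mathcal D_t$ lies in the $\varepsilon$-neighborhood of $\mathcal D_0\cup X_{\rm sing}$ for $|t|\le c\,d^{-3/2}$.*

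This estimate yields results on every member of a family, not only the very general one.

**Theorem 1.3.** *Let $X_0$ be a primitive symplectic variety with $b_2\ge5$ containing a uniruled divisor, and let $X$ be any projective locally trivial deformation of $X_0$.*

1. *Every ample divisor on $X$ has a multiple that is linearly equivalent to a sum of uniruled prime divisors.*
2. *If $\rho(X)\le b_2(X)-4$, then $X$ contains infinitely many uniruled prime divisors.*

For deformations of the moduli spaces $M_v$ and $K_v$, [LMP, Theorem 1.3] gives an ample uniruled divisor over infinitely many components of the polarized moduli space; see also [Be, BG] for O'Grady's types. Theorem 1.3 covers all components.

The hypothesis on $X_0$ cannot be omitted. Let $A$ be an abelian surface and let $\mathfrak A_4\subset \mathrm{SO}_3(\mathbb Z)$ act on $A^3$. The quotient is a terminal primitive symplectic variety with $b_2=6$. It has no uniruled divisor, since a general ruling curve would avoid the singularities and lift to $A^3$.

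**Theorem 1.4.** *On every projective irreducible symplectic manifold with $b_2\ge8$, the union of the uniruled divisors is dense in the Euclidean topology.*

Chen and Lewis [CL] proved density results for general K3 surfaces, and [MP] treats very general manifolds of $K3^{[n]}$ type. Every projective K3 surface contains infinitely many rational curves by [CGL], which uses reduction modulo primes. Our arguments stay in characteristic zero. Theorem 1.4 uses the recent proof of the SYZ conjecture [EM], while Theorems 1.1–1.3 do not. We do not obtain density for $b_2\le7$, nor for varieties without a crepant resolution.

The proof approximates $X$ by Noether–Lefschetz loci, builds trees of rational curves of nearly minimal degree there, and carries them back to $X$ by Theorem 1.2. Several ideas are borrowed. Rigid trees come from [BHT], and our webs replace the rigidifiers of [LL]. Short vectors are excluded by congruences as in [AV17]. Ratner's theorem was first applied to periods in [Ve], and the twisting argument of Section 5 goes back to [BT].

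## 2. Preliminaries

We recall moduli spaces in 2.1 and rulings in 2.2, and prove three lemmas on lattices in 2.3. Terminology is as in [LMP]. The letters $c,C$ denote positive constants that may change from line to line.

### 2.1. Moduli spaces

Let $\mathfrak M$ be a connected component of the moduli space of $\Lambda$-marked $\mathbb Q$-factorial terminal primitive symplectic varieties of dimension $2n$, with $b_2\ge5$. We write $\sigma$ for the symplectic form, $q$ and $(\cdot,\cdot)$ for the BBF form, and $|x|=|q(x)|^{1/2}$. Curve classes are regarded as elements of $\Lambda^\vee\subset\Lambda_{\mathbb Q}$.

We use the following facts [BL, Theorems 1.1 and 1.2].

- The monodromy group $\Gamma$ has finite index in $\mathrm O(\Lambda)$.
- The period map is a surjective local isomorphism. Varieties with the same period are bimeromorphic, hence isomorphic in codimension one.
- A variety with a rational $(1,1)$-class of positive square is projective.

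For $0\ne\alpha\in\Lambda_{\mathbb Q}$, let $\Omega_\alpha$ be the set of periods orthogonal to $\alpha$. If $q(\alpha)\geq0$, we keep only the component on which $\alpha$ lies in the closed positive cone. Then $\Omega_\alpha$ is connected.

### 2.2. Rulings

Let $D$ be a uniruled prime divisor on a projective terminal primitive symplectic variety $X$. By [LMP, Remark 3.2, Theorem 3.8, Corollary 3.9], $D$ has a unique covering family of irreducible rational curves, its *ruling*. The general ruling curve avoids any given subvariety of codimension at least three in $X$, in particular $X_{\rm sing}$.

Thus there are a $\mathbb P^1$-bundle $\mathcal C\to P$ over a smooth variety and a birational quasi-finite morphism $\mathcal C\to D\cap X_{\rm reg}$. The pullback of $\sigma$ comes from a symplectic form on $P$, and we give $P$ the measure $(\sigma\bar\sigma)^{n-1}$.

Let $R_D$ be the class of a ruling curve. A *ruling class* is a class $R_D$ occurring on some member of $\mathfrak M$, projective or not. The set of ruling classes is $\Gamma$-invariant.

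**Lemma 2.1.**

1. *For projective $X\in\mathfrak M$, the class $[D]$ is a positive multiple of $R_D$, and $q(R_D)\ge -C_0$ for a constant $C_0$ depending only on $\mathfrak M$.*
2. *If $X\subset\mathbb P^m$ is cut out by equations of degree at most $a$, the union of the prime divisors with ruling of degree at most $d$ has degree at most $C^d$, where $C=C(m,a)$.*

*Proof.* (1) For $x$ of type $(1,1)$ we have $\int_Dx(\sigma\bar\sigma)^{n-1}=(R_D,x)\operatorname{vol}(P)$. By the Fujiki relations, the integral is also a fixed positive multiple of $(D,x)$. This gives proportionality.

Adjunction on the normalization gives $D\cdot R_D\ge-2$. The classes of all Weil divisors lie in a fixed lattice $\frac1c\Lambda$, as one sees on a simultaneous resolution. If $q(R_D)<0$, it follows that $q(R_D)=(D\cdot R_D)^2/q(D)\ge-4c^2$.

(2) Consider the affine variety of $(m+1)$-tuples of binary forms of degree $k\le d$ satisfying the equations of $X$. By Bézout's inequality, the degrees of its components sum to at most $a^{(m+1)(k+1)}$. Evaluation at a point is a linear projection. Since $X$ is not uniruled, it maps a component containing the parametrizations of the ruling of $D$ dominantly to the cone over $D$. Linear projection does not increase degrees. ∎

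### 2.3. Lattices

Call a prime $p$ *$M$-admissible* if $p\equiv-1 \bmod 8M!$. By quadratic reciprocity, $1,\dots,M$ are then squares modulo $p$, and $-1,\dots,-M$ are not.

For $e$ isotropic and $v\in e^\perp$, the Eichler transvection is
$$E_v(z)=z+(z,e)v-(z,v)e-\tfrac12q(v)(z,e)e .$$
The map $v\mapsto E_v$ is a homomorphism, so $E_v\in\Gamma$ when $e\in\Lambda$ and $v$ is a sufficiently divisible lattice vector.

**Lemma 2.2.** *Let $x,y\in\Lambda$ be nonzero. For almost all primes $p$, the set $\{(x,\gamma y):\gamma\in\Gamma\}$ contains arbitrarily large integers in every residue class modulo $p^2$. Moreover, the rays of the vectors $\gamma y$ accumulate at every isotropic ray.*

*Proof.* By Meyer's theorem, rational isotropic rays exist, so they are dense among all isotropic rays. Choose an isotropic $e\in\Lambda$ with $(e,x)(e,y)\neq0$, and a lattice $L\subset e^\perp$ of signature $(2,b_2-4)$ with $E_L\subset\Gamma$.

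The function $v\mapsto(x,E_vy)$ on $L$ is a quadratic polynomial in at least three variables with nondegenerate indefinite leading form. It takes every value modulo $p^2$ for almost all $p$, and is unbounded above on each coset of $p^2L$. Finally, $E_{mv}y/m^2\to-\frac12q(v)(y,e)e$, and $q(v)$ can have either sign. ∎

**Lemma 2.3.** *A non-empty open cone in $\{q>0\}\subset\Lambda_{\mathbb R}$ meets all but finitely many $\Gamma$-orbits of primitive vectors of positive square.*

*Proof.* We may assume $\Gamma\subset G=\mathrm{SO}^0(3,b_2-3)$. Distinct orbits of primitive vectors give distinct finite volume orbits of $G'=\mathrm{SO}^0(2,b_2-3)$ in $\Gamma\backslash G$.

The group $G'$ is generated by unipotents and lies in no proper parabolic subgroup. By Dani–Margulis [DM], a sequence of distinct orbit measures therefore loses no mass. By Mozes–Shah [MS, Theorem 1.1], each limit is homogeneous, and small translates of its support eventually contain the orbits. As $G'$ is maximal connected and has finite index in its normalizer, the limit is the Haar measure. ∎

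**Lemma 2.4.** *Let $X\in\mathfrak M$ be projective and $h$ ample. There is a subspace $V\subset H^{1,1}(X,\mathbb R)$ of codimension at most one, containing $\mathrm{NS}(X)$, with the following property. For every $u\in V\cap h^\perp$ outside $\mathrm{NS}(X)_{\mathbb R}$, there are primitive $\lambda_i\in\Lambda\cap h^\perp$ whose rays tend to that of $u$, with*
$$|\lambda_i|\to\infty,\qquad |(\lambda_i,\sigma)|\le|\lambda_i|^{-3/5}.$$

*Proof.* Let $T$ be the transcendental lattice. Write $T_{\mathbb R}=\Pi\oplus E$, where $\Pi=\langle\operatorname{Re}\sigma,\operatorname{Im}\sigma\rangle$ and $E$ is the $(1,1)$-part. Choose a Euclidean product making this sum orthogonal. Duals and complements in $T_{\mathbb R}$ refer to this product.

Let $A_s$ act by $e^{2s/3}$ on $\Pi$ and by $e^{-s}$ on $E$. Let $f(s)\le0$ be the least logarithmic covolume of a subgroup of $A_s^{-1}T^*$, the zero subgroup having covolume one. Locally $f$ is the minimum of finitely many smooth functions. Hence there are $s_i\to\infty$ with $f'(s_i)\le1/3$.

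Let $S_i$ be the span of a minimizing subgroup at time $s_i$. We may assume $S_i\to S$. We have
$$f'(s_i)=\operatorname{tr}(\mathrm{pr}_{S_i}\mathrm{pr}_E)-\tfrac23\operatorname{tr}(\mathrm{pr}_{S_i}\mathrm{pr}_\Pi).$$
The last trace is at most $2$, so $\dim(S\cap E)\le5/3$. Therefore $V=\mathrm{NS}(X)_{\mathbb R}\oplus\mathrm{pr}_E(S^\perp)$ has codimension at most one.

By minimality, the projection of $A_{s_i}^{-1}T^*$ to $S_i^\perp$ has no nonzero vector of length less than one. By transference, its dual lattice $A_{s_i}T\cap S_i^\perp$ has bounded covering radius.

Write $u=u_0+\mathrm{pr}_E(y)$ with $u_0\in \mathrm{NS}(X)_{\mathbb R}$ and $y\in S^\perp$, and fix a large $M$. For large $i$, choose $\lambda'\in T$ with $A_{s_i}\lambda'=My+O(1)$, and $\lambda''\in\mathrm{NS}(X)\cap h^\perp$ with $\lambda''=Me^{s_i}u_0+O(1)$. The ray of $\lambda=\lambda'+\lambda''$ is within $O(1/M)$ of that of $u$, and $|(\lambda,\sigma)|\le C_M|\lambda|^{-2/3}$.

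Let $M\to\infty$ slowly and pass to primitive vectors. Their lengths tend to infinity because the ray of $u$ is irrational. ∎

## 3. Deforming rational curves on primitive symplectic varieties

### 3.1. Trees

Let $X\in\mathfrak M$ be projective, and let $D\ne D'$ be uniruled prime divisors. A *junction* of $D$ and $D'$ is a component of $D\cap D'$ on which $\sigma^{n-1}$ does not vanish identically.

Extend $\mathcal C\to D$ and $\mathcal C\to P$ to morphisms on a smooth compactification. A prime divisor of the compactification dominates $P$ exactly when $\sigma^{n-1}$ is nonzero on it. Consequently a general ruling curve of $D$ meets every junction, and meets $D'$ only in general points of junctions. Conversely, a general point of a junction lies on general ruling curves of both divisors.

**Definition 3.1.** A *tree* is an irreducible family of genus zero stable maps to $X$ whose general member satisfies the following conditions.

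1. Each non-contracted component is the normalization of a ruling curve, and sweeps out the corresponding divisor as the map varies.
2. Each contracted component meets exactly three other components, none of them contracted.
3. Two non-contracted components that meet each other, or meet the same contracted component, rule different divisors.

**Proposition 3.2.** *Let $X$ be a fiber of a Kuranishi family $\mathcal X\to S$, and consider a tree of class $\beta$ on $X$. Let $B$ be the connected component through $X$ of the Hodge locus of $\beta$. Then there is a ruled family over $B$ containing all divisors swept out by the tree. Its fibers are covered by components of stable maps of class $\beta$. With suitable positive multiplicities, they have class in $\mathbb Q\beta$.*

*Proof.* Let $M$ be a component of $\overline M_0(X,\beta)$ containing the tree. We first show that $\dim M=2n-2$.

Specialize a general $g\in M$ to a general member $f$ of the tree. A non-contracted component of $g$ specializes to a connected subcurve of $f$. It sweeps out an irreducible proper subvariety of $X$, which contains every divisor ruled by a component of that subcurve. By conditions 2 and 3, the subcurve has just one non-contracted component.

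Hence $g$ is obtained from $f$ by moving these components in their rulings, and possibly absorbing some contracted components into a neighbor. Neighboring ruling curves still meet, and each determines the next up to finitely many choices. The remaining contracted components have no moduli. Thus $\dim M=2n-2$.

We now argue as in [LMP, Proposition 3.5]. The image of $f$ lies in the smooth locus, so a component $\mathcal M$ of the relative space of stable maps through $f$ has dimension at least $\dim S+2n-3$. It maps properly to the hypersurface $B$, with fiber dimension at most $2n-2$ at $f$. It therefore surjects onto $B$.

Evaluation is quasi-finite at a general point of each non-contracted component of $f$. So the corresponding components of the universal curve sweep out a divisor in $\mathcal X_B$. This divisor contains no fiber, since no fiber is uniruled. The cycle class of its fibers is constant, and lies in $\mathbb Q\beta$ at a very general point. ∎

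**Lemma 3.3.** *Let $\alpha$ be a ruling class and let $X\in\mathfrak M$ have period in $\Omega_\alpha$. Then $X$ carries a nonzero effective divisor with uniruled components and class in $\mathbb Q\alpha$. If $q(\alpha)>0$, this divisor can be taken to be covered by components of stable maps of class $\alpha$, and $X$ has a ruling of class $\alpha$ when its period is very general.*

*Proof.* Consider Kuranishi families restricted to connected open subsets of $\Omega_\alpha$. Call such a chart good if its very general fiber contains a uniruled divisor. When $q(\alpha)>0$, require in addition that the ruling have class $\alpha$.

By [LMP, Theorem 1.1] and properness, a good chart exists, and all fibers of a good chart satisfy the conclusion. Very general fibers of overlapping charts are isomorphic in codimension one. If $q(\alpha)>0$ they are isomorphic, being projective of Picard rank one. Since $\Omega_\alpha$ is connected, every chart is good. ∎

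### 3.2. Webs

A *web* on $X$ is a non-empty finite set of uniruled prime divisors such that the general ruling curve of each member meets the union of the others in at least two points. Points are counted on the normalization, without multiplicity.

**Lemma 3.4.** *Every infinite set $\mathcal S$ of uniruled prime divisors on $X$ contains a web.*

*Proof.* The rational functions with divisor supported on members of $\mathcal S$ generate a subfield of $\mathbb C(X)$. Choose generators $\varphi_1,\dots,\varphi_s$ among these functions. Let $\mathcal A\subset\mathcal S$ be a finite set that supports their divisors and has the same span as $\mathcal S$ in $\mathrm{Pic}(X)_{\mathbb Q}$. Resolve $(\varphi_1,\dots,\varphi_s)$ and take the Stein factorization $\widetilde X\to Z$, with $\widetilde X$ smooth.

Every $D\in\mathcal S\setminus\mathcal A$ occurs in the divisor of a function in the subfield, so it does not dominate $Z$. With finitely many exceptions, $D$ is therefore generically a union of smooth fibers.

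Suppose that the general ruling curve of such a $D$ meets $\bigcup\mathcal A$ in at most one point. Then each $\varphi_i$ is constant on that curve, so some smooth fiber is uniruled. Uniruledness is invariant in smooth projective families, so $X$ would be uniruled. Thus almost all members of $\mathcal S$ have ruling curves meeting $\bigcup\mathcal A$ in at least two points.

Let $J(A,D)$ be the set of junctions of $A$ and $D$. Pass to an infinite set of such divisors $D$ on which, for each $A\in\mathcal A$, the map $D\mapsto J(A,D)$ is either constant, or injective with non-empty values. Take two of them, $D$ and $D'$, together with all $A$ of the second kind. We claim that this is a web.

The ruling of an $A$ of the second kind meets $D\cup D'$ along two different junctions. A point where the ruling of $D$ meets an $A$ of the first kind also lies on $D'$, and symmetrically for $D'$. This proves the claim. ∎

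**Lemma 3.5.** *For every web there is a non-empty sum $w$ of ruling classes of its members, called a period, with the following property. Let $F_1,\dots,F_k$ be uniruled prime divisors outside the web, not necessarily distinct, that pair positively with all its members. For every $L\ge k$, there is a tree of class $Lw+\sum R_{F_i}$ sweeping out all the $F_i$.*

*Proof.* We build a chain of ruling curves of the web, leaving each curve at a point different from the one where we entered it.

Suppose the current curve rules $D$. If some other member meets it in at least two points, we always continue with one fixed such member. Otherwise the entry point is determined by the previous member, and we fix a member meeting the curve elsewhere. In both cases the next member depends only on the previous two. So the sequence is periodic after discarding an initial segment. Let $w$ be the class of one period, which has at least two components.

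Take $L$ periods. Attach a ruling curve of $F_i$ to the first component of the $i$-th period, at a point where that component meets $F_i$. If this point is a node of the chain, insert a contracted component. No node is used twice, and Definition 3.1 is satisfied. ∎

We call the attached curves *teeth*.

**Remark 3.6.** Suppose the very general fiber of a polarized family over a ball carries a web. The relative cycle spaces have countably many components, each proper over the base. So the members of the web and their rulings spread out over a generically finite cover of the base. The numbers of intersection points are generically constant. Hence all fibers outside a proper closed analytic subset carry a web with the same classes and the same period.

### 3.3. The speed of a ruled family

On the unit ball $\mathbb B\subset\mathbb C^{2n}$ put $\omega=i\partial\bar\partial|z|^2$ and $u=1-|z|^2$. When $\mathbb B$ is a relatively compact coordinate ball in a manifold, we extend $u$ by zero.

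**Lemma 3.7.** *Let $f$ be a holomorphic map from $\mathbb P^1$ to such a manifold, $\theta$ a smooth $(1,0)$-form on $\mathbb P^1$, and $\kappa$ a smooth $(0,1)$-form on $\overline{\mathbb B}$. For $p\ge5$,*
$$\Big|\int\theta\wedge f^*(u^{p-1}\kappa)\Big|\le C\sqrt p\,\int|d\theta|\,\int f^*(u^{p-2}\omega),$$
*where $C$ depends only on $n$ and the $C^1$-norm of $\kappa$.*

*Proof.* Since $\mathbb P^1$ has no holomorphic one-forms, the Cauchy formula expresses $\theta$ as an integral of the forms $d\zeta/(\zeta-a)$ against a constant multiple of $d\theta(a)$. Write $\zeta-a=e^{r+i\phi}$. Wedging a $(0,1)$-form with $d\zeta/(\zeta-a)$ is the same as wedging it with $2\,dr$. Put $g=u^{(p-1)/2}\circ f$. It thus suffices to bound $\int dr\,\big|\oint g^2f^*\kappa\big|$, where $\oint$ is taken over the circles $r=\text{const}$.

On such a circle put
$$I=\oint g\,|f_\phi|\,d\phi,\qquad I'=\oint|g_\phi|\,d\phi,\qquad g_0=\min g .$$
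We have $0\le g^2-g_0^2\le2gI'$. If $g_0>0$, the image loop lies in $\mathbb B$ and has length at most $I/g_0$, so Stokes' theorem gives $g_0^2\,|\oint f^*\kappa|\le CI^2$. In all cases,
$$\Big|\oint g^2f^*\kappa\Big|\le C(I^2+II').$$

Let $Q=\int f^*(u^{p-2}\omega)$. By Cauchy–Schwarz, $\int I^2dr\le CQ$. The identity $\int f^*i\partial\bar\partial u^{p-1}=0$ reads
$$(p-2)\int f^*(u^{p-3}\,i\partial u\wedge\bar\partial u)=Q .$$
Hence $\int I'^2dr\le C\int|\nabla g|^2\le CpQ$. Another application of Cauchy–Schwarz concludes the proof. ∎

*Proof of Theorem 1.2.* By compactness, it suffices to treat one product chart $\mathbb B\times B'$ around a smooth point of $X$. Assuming $\mathcal D_0\cap\mathbb B=\emptyset$, we show that $\mathcal D_t$ misses $\frac12\mathbb B$ for $|t|\le cd^{-3/2}$. We restrict to a line through the origin of $B$ and give the restricted family its reduced structure. All constants will be uniform in the line.

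Take a projective simultaneous resolution of $\mathcal X\to B$ that is an isomorphism over the smooth locus. It has a relative polarization of the form $mH-E$ with $E$ exceptional. General ruling curves avoid $E$, so they have area at most $Cd$. On the resolution choose a smooth $(1,0)$-lift $\xi$ of $\partial_t$ that equals the product lift in the chart.

Put $p=d+4$ and
$$M_k(t)=\int_{\mathcal D_t}u^k\omega^{2n-1}.$$
These are continuous functions of $t$, the fibers being counted as cycles.

Stratify the spaces of maps from $\mathbb P^1$ to fibers of $\mathcal D$. This shows that, for $t$ outside a countable set, every general ruling curve $f$ in $\mathcal D_t$ extends to a holomorphic family $f_t$ with values in $\mathcal D$. Set
$$v=\partial_tf-\xi\circ f,\qquad \theta=\sigma_t(v,df).$$
Since $\bar\partial v=-f^*\bar\partial\xi$, the form $d\theta=\bar\partial\theta$ is bounded by a constant times the area form of $f$. Thus $\int|d\theta|\le Cd$.

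Define a smooth $(0,1)$-form $\kappa_t$ on $\overline{\mathbb B}$ by
$$\partial u\wedge\omega^{2n-1}=\sigma_t^n\wedge\kappa_t\wedge\bar\sigma_t^{n-1}.$$
The current $[\mathcal D]$ is closed and has no vertical component. So the distributional derivative of $M_p$ is an integrable function, given almost everywhere by
$$\partial_tM_p=\int_{\mathcal D_t}\iota_v\big(\partial u^p\wedge\omega^{2n-1}\big)=np\sum_P\int_P\Big(\int_{\mathbb P^1}\theta\wedge f^*(u^{p-1}\kappa_t)\Big)(\sigma_t\bar\sigma_t)^{n-1}.$$
The sum runs over the bases of the rulings of the components of $\mathcal D_t$. The second equality holds because $(\sigma_t\bar\sigma_t)^{n-1}$ is a top form on $P$. Lemma 3.7 now gives
$$|\partial_tM_p|\le Cd\,p^{3/2}M_{p-2}.$$

By Lemma 2.1(2), $\mathcal D_t\cap\mathbb B$ has volume at most $C^d$. As $p>d$, Hölder's inequality yields $M_{p-2}\le CM_p^{1-2/p}$. Therefore $M_p^{2/p}$ is Lipschitz with constant $Cd^{3/2}$. It vanishes at $t=0$.

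If $\mathcal D_t$ meets $\frac12\mathbb B$, Lelong's lower bound for the volume in a ball of radius $1/4$ gives $M_p(t)\ge c(7/16)^p$. Then $M_p(t)^{2/p}\ge c$, and so $|t|\ge cd^{-3/2}$. ∎

## 4. Uniruled ample divisors

In this section we assume that $\mathfrak M$ has at least one ruling class.

### 4.1. Existence

**Proposition 4.1.** *For every $h\in\Lambda$ with $q(h)>0$, the ray of $h$ contains infinitely many ruling classes.*

*Proof.* By Lemma 2.1, there is $M$ such that on projective members every ruling class of negative square has a multiple in $\Lambda$ with square in $[-M,0)$.

*Step 1: some ruling class has positive square.* Let $y\in\Lambda$ be primitive on the ray of a ruling class, and suppose $q(y)\le0$. For a large prime $p$, Lemma 2.2 gives $\gamma$ with $(y,\gamma y)$ large and congruent to $q(y)+p$ modulo $p^2$.

The saturation $N$ of $\langle y,\gamma y\rangle$ is hyperbolic, and $p$ divides its discriminant. If $q(y)\ne0$, this holds because $p$ divides the Gram determinant exactly once. If $q(y)=0$, it holds because independent primitive isotropic vectors in a unimodular plane over $\mathbb Z_p$ pair to a unit.

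Take $X$ with $\mathrm{NS}(X)=N$ and period in $\Omega_y\cap\Omega_{\gamma y}$. By Lemma 3.3 it has rulings with independent classes $R_1,R_2$. They satisfy $(R_1,R_2)\ge0$ and
$$(R_1,R_2)^2-q(R_1)q(R_2)\ge cp .$$
If neither has positive square, both squares lie in $[-C_0,0]$, so $(R_1,R_2)$ is large. The two rulings then form a tree of positive square, and Proposition 3.2 applies.

*Step 2: a special member of $\Omega_h$.* Now let $y\in\Lambda$ lie on the ray of a ruling class of positive square. Enlarge $M$ so that $q(h),q(y)\le M$, and take a large $M$-admissible prime $p$. Lemma 2.2 gives $\gamma$ with $(h,\gamma y)$ large and
$$(h,\gamma y)^2-q(h)q(y)\equiv p \pmod{p^2}.$$
The saturation $N$ of $\langle h,\gamma y\rangle$ is hyperbolic and anisotropic. Modulo $p$ its form has rank one and represents only squares. So $N$ has no nonzero vector with square in $[-M,0]$.

Take $X$ with period in $\Omega_h$ and $\mathrm{NS}(X)=N$. All its ruling classes lie in the positive cone. The lattice $N$ has an isometry of infinite order, a power of which extends to an element of $\Gamma$. Hence the rays of translates of $\gamma y$ approach both boundary rays of the positive cone. By Lemma 3.3, so do the rays of ruling classes on $X$.

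*Step 3: trees.* Let $\ell:N_{\mathbb Q}\cap\Lambda^\vee\to\mathbb Z$ be a nonzero linear form vanishing on $h$. On ruling classes of $X$ it is unbounded above and below. Lemma 3.4 gives a web on the side $\ell>0$, with period $w$.

For a ruling class $R$ with $\ell(R)\le-\ell(w)$, take $-\ell(R)$ periods and $\ell(w)$ teeth of class $R$. This tree has class in $\mathbb Qh$, so it deforms along the Hodge locus of $h$. If the ruling classes on the ray of $h$ were bounded, the special fibers of the resulting ruled families would be covered by rational curves of bounded degree. But $R$ is unbounded. ∎

By Lemma 3.3, **every rational class in the positive cone of a projective $X\in\mathfrak M$ is a positive combination of uniruled prime divisors.**

### 4.2. A bound for the degree

Let $\mu(k)\ge1$ be minimal such that, for each $\beta\in\Lambda$ with $0<q(\beta)\le k$, some $m\beta$ with $0<m\le\mu(k)$ is a ruling class. This number is finite, since such $\beta$ form finitely many $\Gamma$-orbits.

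**Setting 4.2.** Fix a projective $X\in\mathfrak M$, an ample class $h$, and a small ball $B$ around $X$ in the Hodge locus of $h$. The very general fiber over $B$ has infinitely many uniruled divisors, hence a web. Let $w=rh$ be its period.

For primitive $\lambda\in\Lambda\cap h^\perp$ with $\lambda^\perp\cap B\neq\emptyset$, let $X_\lambda$ be a very general fiber over $\lambda^\perp\cap B$. By Remark 3.6, for all but finitely many $\lambda$ it carries a web with classes in $\mathbb Qh$ and period $w$.

Let $j$ be the least integer with $j|h|>|\lambda|$. Then $0<q(jh\pm\lambda)\le C|\lambda|$. Put $\mu_\lambda=\mu(C|\lambda|)$. Lemma 3.3 provides effective divisors $F_\pm$ on $X_\lambda$ with uniruled components and with classes on the rays of $jh\pm\lambda$. The rulings of their components have classes $ah+b\lambda$ with
$$a,b\in\tfrac1\delta\mathbb Z,\qquad 0<a\le\mu_\lambda j,\qquad |b|\le C\mu_\lambda. \tag{4.1}$$
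Here the integer $\delta$ is independent of $\lambda$, and the last bound follows from Lemma 2.1(1).

**Proposition 4.3.** *We have $\mu(k)\le(\log k)^C$ for large $k$.*

*Proof.* In Setting 4.2, choose an open cone of vectors $xh+y$ such that $y\in h^\perp$, the hyperplane $y^\perp$ meets $B$, and $x|h|>2|y|$. After shrinking the cone, every primitive $\lambda$ on the ray of such a $y$ is non-exceptional in Setting 4.2 and has $j\ge2+\delta r$. Indeed, a compact set of negative directions contains only finitely many lattice vectors of bounded length.

Let $\beta$ be primitive of large square. By Lemma 2.3 we may assume it lies in this cone. Write $q(h)\beta=mh+i\lambda$ with positive integers $m,i$ and $\lambda$ primitive. Then $|\lambda|\le C|\beta|$ and $m/i\ge2(j-1)$.

Some component of $F_+$ has ruling class $R=ah+b\lambda$ with $0<a\le jb$. Fix once and for all a positive integer $s$ with $s/(\delta r)\in\mathbb Z$. Take $si$ teeth of class $R$ and
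$$L=\frac{s(bm-ia)}r\ \ge\ si\,\frac{j-2}{\delta r}\ \ge\ si$$
periods. The resulting tree has class $sb\,q(h)\beta$.

By Proposition 3.2 and (4.1), the ray of $\beta$ contains a ruling class $m'\beta$ with $m'\le C\mu_\lambda$. Therefore $\mu(k)\le C\mu(C\sqrt k)$. Iterating $O(\log\log k)$ times proves the claim. ∎

### 4.3. Approximation

**Proposition 4.4.** *Let $X\in\mathfrak M$ be projective, let $K$ be the Euclidean closure of the union of its uniruled divisors, and let $V$ be as in Lemma 2.4. Let $0\neq\eta\in V$ lie on the boundary of the positive cone. Then there are $t_i\to0$ in $B$ and effective divisors $F_i\subset X_{t_i}$ whose rays tend to that of $\eta$ and whose supports accumulate only in $K\cup X_{\rm sing}$.*

*Proof.* If $\eta\in\mathrm{NS}(X)_{\mathbb R}$, take $t_i=0$ and use 4.1. Otherwise scale $\eta$ so that $\eta=h+u$ with $u\perp h$, and let $\lambda$ run through the sequence given by Lemma 2.4.

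The functions $(\lambda,\sigma_t)/|\lambda|$ on $B$ converge to $(u,\sigma_t)/|u|$, whose differential at $0$ is nonzero. We can therefore choose $X_\lambda=X_t$ with
$$|t|\le C|\lambda|^{-8/5}.$$
The rays of the divisors $F_+$ tend to that of $\eta$.

Let $D$ be a component of $F_+$, with ruling class $ah+b\lambda$. If $b=0$, its ruling is a tree with class in $\mathbb Qh$. Otherwise, some component $D'$ of $F_++F_-$ has ruling class $a'h+b'\lambda$ with $bb'<0$. Take $\delta|b'|$ teeth ruling $D$ and $\delta|b|$ teeth ruling $D'$, on $\delta(|b|+|b'|)$ periods of the web. This again gives a tree with class in $\mathbb Qh$.

In both cases, (4.1) and Proposition 4.3 bound the degree of the tree by
$$d=C\mu_\lambda^2|\lambda|\le|\lambda|(\log|\lambda|)^C.$$
Proposition 3.2 puts $D$ in a ruled family over $B$ with rulings of degree at most $d$. Its central fiber lies in $K$. Since $d^{3/2}|t|\to0$, Theorem 1.2 concludes the proof. ∎

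*Proof of Theorem 1.3.* Let $Y\to X$ be a $\mathbb Q$-factorial terminalization. It deforms along with $X$ over $\mathrm{Def}^{\rm lt}(X)$ by [BL, Proposition 5.22].

We first check that the deformation type of $Y$ has a ruling class. If $Y\to X$ contracts a divisor, that divisor is uniruled. Otherwise $X$ and $X_0$ are terminal. Let $\alpha$ be the class of a ruling on $X_0$. The period map for $X_0$ misses only countably many points [BL, Theorem 1.1], so the proof of Lemma 3.3 gives uniruled divisors over all $\Omega_{\gamma\alpha}$. By the last assertion of Lemma 2.2, one of these loci meets $\mathrm{Def}^{\rm lt}(X)$. Thus a deformation of $Y$ contains a uniruled divisor.

Item (1) now follows from 4.1 by pushing forward from $Y$, because $h^1(\mathcal O_X)=0$.

For (2), we may replace $X$ by $Y$, which has the same transcendental rank. The hypothesis gives $V\ne\mathrm{NS}(X)_{\mathbb R}$. Choose $\eta$ as in Proposition 4.4 and a transcendental class $y$ with $(y,\eta)\ne0$.

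Suppose that $K$ is a finite union of divisors. Then $K\cup X_{\rm sing}$ is a deformation retract of a neighborhood in $\mathcal X$, and this neighborhood contains $F_i$ for large $i$. By the Fujiki relations, $y\,h^{2n-2}$ vanishes on every divisor of $X$. It therefore vanishes on $H_{4n-2}(K\cup X_{\rm sing})$, and hence on $F_i$. The Fujiki relations then give $(y,F_i)=0$, which contradicts $(y,\eta)\neq0$. ∎

### 4.4. Deforming beyond the Hodge locus

*Proof of Theorem 1.1.* On a $\mathbb Q$-factorial terminalization, choose an ample class $h$ in $\mathbb QH+H^2(X,\mathbb Q)^\perp$. It remains algebraic along the polarized locally trivial deformations of $X$. We may thus assume that $X\in\mathfrak M$ and that $B$ is the Hodge locus of $h$.

Let $D$ be the given divisor. By Proposition 3.2 we may assume that $N=\langle h,R_D\rangle_{\mathbb Q}$ has dimension two. Over the Hodge locus $B_N\subset B$ of $N$, the divisor $D$ lies in an irreducible ruled family $\mathcal D'$.

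It suffices to extend over $B$ one component $D_1$ of a very general fiber of $\mathcal D'$. Indeed, Proposition 3.2 produces only countably many families, so the extension will contain $\mathcal D'$. Let $X_1$ be the corresponding fiber of $\mathcal X$. Since $\rho(X_1)=2\le b_2-4$, it carries a web, by Theorem 1.3(2) and Lemma 3.4.

*Claim: the rays of ruling classes on $X_1$ are dense near the ray of $h$ in $N_{\mathbb R}$.*

Fix $x\in N$ close to $h$. Take primitive $\lambda\in\Lambda\cap N^\perp$ with $|\lambda|\to\infty$ whose hyperplanes meet $B_N$. Let $X_\lambda$ be very general over $\lambda^\perp\cap B_N$. By Remark 3.6, it carries a web with fixed period in $N$. Identify the spaces $N_{\mathbb R}\oplus\mathbb R\lambda$ isometrically with one another, and put $\eta_\pm=x/|x|\pm\lambda/|\lambda|$.

By 4.1, the isotropic class $\eta_\pm$ is a limit of positive combinations of ruling classes on $X_\lambda$. So there are ruling classes $R_\pm$ with
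$$(R_\pm,\eta_\pm)\le o(1)\,(R_\pm,h).$$
They do not lie in $N$, since $x-h/2$ is ample. Lemma 2.1(1) then shows that $(R_\pm,h)\to\infty$, and that their limit rays lie in the closed positive cone. By the displayed inequality, the rays of $R_\pm$ tend to those of $\eta_\pm$.

Form a tree with one tooth on each period, using teeth $R_+$ and $R_-$ in proportions that cancel $\lambda$. It deforms over $B_N$. On a very general fiber every component has class in $N$, so no tooth remains a separate component.

Take a component whose specialization contains a tooth. This specialization is a subtree with a bounded number of web curves per tooth, and the $\lambda$-parts of its teeth cancel. So the ray of its class tends to that of $x$. The component sweeps out a divisor, which proves the claim.

Let $\ell$ be a nonzero integral linear form on $N\cap\Lambda^\vee$ with $\ell(h)=0$. By the claim and Lemma 3.4, $X_1$ has a web of ample divisors, not containing $D_1$, whose period $w$ satisfies $k=\ell(w)>0$. The claim also gives a ruling class $R$ with $\ell(R)<0$ and
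$$L=-\ell(R)-\ell(R_{D_1})\ge2k .$$
Take $L$ periods, $k$ teeth of class $R$, and $k$ teeth ruling $D_1$. This tree has class in $\mathbb Qh$. Proposition 3.2 gives a ruled family over $B$, and we take an irreducible component containing $D_1$. ∎

## 5. Density of uniruled divisors

From now on $\mathfrak M$ parametrizes manifolds. We give each of them the volume form $(\sigma\bar\sigma)^n$, normalized to total mass one. Birational maps preserve it.

The positive cone is cut by the hyperplanes of MBM classes into chambers. Each chamber is carried by a Hodge isometry to the Kähler cone of a birational model [AV15, Ma]. Primitive MBM classes, which include those proportional to prime exceptional divisors, have square at least $-M$ for a fixed $M$ [AV20].

### 5.1. Lagrangian fibrations

**Lemma 5.1.** *Let $X$ be projective and $e\in\mathrm{NS}(X)$ primitive and isotropic.*

1. *A birational model $X'$ of $X$ has a Lagrangian fibration and contains a uniruled divisor.*
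2. *If $(e^\perp\cap\mathrm{NS}(X))/e$ is not rationally spanned by vectors of square at least $-M$, then $X'$ has a birational automorphism $g$ such that $\|Dg^m\|\to\infty$ almost everywhere.*

*Proof.* (1) Only finitely many walls cross a rational segment from $\pm e$ to a general ample class [MY]. After a Hodge isometry, we may thus assume that $e$ is nef on a birational model $X'$. By [EM, Theorem 1.2], a nonzero nef isotropic class defines a Lagrangian fibration $\pi:X'\to Z$.

Let $Z^\circ\subset Z_{\rm reg}$ be the locus over which $\pi$ is smooth. Since $b_1(X')=0$, the global invariant cycle theorem shows that $R^1\pi_*\mathbb R$ has no nonzero section over $Z^\circ$. In particular $Z^\circ$ is not simply connected. As $X'$ is simply connected and $\pi$ is equidimensional, $Z\setminus Z^\circ$ contains a divisor.

A general fiber over this divisor is multiple or has uniruled components [HO, Theorem 1.3]. There are no multiple fibers in codimension one [Ki, Theorem 1.1]. This proves (1).

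(2) A vertical prime divisor is exceptional or has class in $\mathbb Qe$. So some line bundle with class in $e^\perp$ is non-torsion on the generic fiber. It is numerically trivial there, because the kernel of restriction to a smooth fiber is $e^\perp$. Through a polarization, a multiple of it defines a fiberwise translation $g$ of infinite order.

In real-analytic flat coordinates over $Z^\circ$ we have $g^m(z,x)=(z,x+ma(z))$. If $da$ vanished identically, $a$ would be a flat section of a torus bundle. The associated real local system has no invariants, so such sections form a finite group. Hence $da\ne0$ almost everywhere. ∎

By Meyer's theorem and Lemma 5.1(1), the standing assumption of Section 4 holds for $\mathfrak M$.

### 5.2. Proof of Theorem 1.4

The next lemma is analogous to the relation between supports of Green currents and Fatou sets in complex dynamics [DS].

**Lemma 5.2.** *Let $X$ be projective with a fixed Kähler form $\omega_X$, and let $V$ be as in Lemma 2.4. Suppose that $U'\Subset U\subset X$ are balls meeting no uniruled divisor. Fix $X_0\in\mathfrak M$ with a Kähler form $\omega_0$. There is a constant $A$ with the following property.*

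*Let $(X_t,\omega_t)$ be a sufficiently small Kähler deformation of $(X_0,\omega_0)$, and let $\psi:X\dashrightarrow X_t$ be birational with $\psi^*[\omega_t]\in V$. Then $\|D\psi\|$ and $\|(D\psi)^{-1}\|$ are at most $A$ on a subset of $U'$ with at least three quarters of its volume.*

*Proof.* Take weak limits of the normalized divisors in Proposition 4.4, and then positive combinations. This shows that every class of $V$ in the positive cone contains a closed positive current vanishing on $U$.

Take such a current in the class $\psi^*[\omega_t]$, and write its pushforward as $\omega_t+dd^c\varphi$ with $\sup\varphi=0$. The $L^1$-norm of $\varphi$ is bounded in terms of $(X_0,\omega_0)$. The same holds for $\varphi\circ\psi$, because $\psi$ preserves volume.

On $U$ we have $\psi^*\omega_t=-dd^c(\varphi\circ\psi)$. This holds first outside a subset of codimension two, and then everywhere by extension of plurisubharmonic functions. Integration against a cutoff function gives
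$$\int_{U'}\psi^*\omega_t\wedge\omega_X^{2n-1}\le C .$$
Chebyshev's inequality bounds $D\psi$ on three quarters of $U'$. Preservation of volume then bounds its inverse there. ∎

*Proof of Theorem 1.4.* Density is invariant under birational maps. It also descends along generically finite dominant rational maps.

*Step 1: $X$ satisfies the hypothesis of Lemma 5.1(2).* Replace $X$ by $X'$. If density failed, we could apply Lemma 5.2 with $X_0=X$, an ample class $[\omega_0]$, and $\psi=g^m$. This would contradict $\|Dg^m\|\to\infty$ almost everywhere.

*Step 2: $\rho(X)\ge5$.* By Meyer's theorem and Lemma 5.1, we may assume that $X$ has a Lagrangian fibration, with primitive isotropic class $e$. Consider its degenerate twistor deformations $X^t$ for $t\in\mathbb C$, which have periods $\sigma+te$. They are Kähler [SV, Theorem 1.1]. They are obtained by regluing $X$ with the flows $\exp(t\xi_{ij})$ of a cocycle of vertical vector fields [Ab, Theorem 2.2.10].

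Choose a multisection $\Sigma$ of degree $r$ and a large prime $p\equiv1\bmod r$. The rational self-map given on the fiber over $z$ by
$$x\mapsto x+\frac{p-1}{r}\sum_{s\in\Sigma_z}(x-s)$$
intertwines translation by $a$ with translation by $pa$. It therefore induces dominant maps $X^{t/p}\dashrightarrow X^t$.

Choose a transcendental $v\in\Lambda$, independent of $p$, with $q(v)\ne0$ and $E_v\in\Gamma$. Put $t=-(\sigma,v)$. Then $X^t$ has period $E_v\sigma$, so it is birational to $X$. The manifold $X^{t/p}$ has period $E_{v/p}\sigma$, so it is projective with the same Picard number as $X$. Let $N$ be its Néron–Severi lattice.

For $x\in N$, the class $x-(x,e)v/p$ is orthogonal to $\sigma$, hence to $v$. Thus $p$ divides $(x,e)$ for all $x\in N$, and so $p$ divides $\operatorname{disc}N$.

On the other hand, $N$ contains $e^\perp\cap\mathrm{NS}(X)$, and hence a definite lattice of rank three independent of $p$. So $N\otimes\mathbb Z_p$ contains a unimodular hyperbolic plane. Weak approximation on the isotropic quadric gives a primitive isotropic $e'\in N$ with $(e',N)\not\subset p\mathbb Z$. Then $p$ divides the discriminant of $(e'^\perp\cap N)/e'$.

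By Hadamard's inequality, for large $p$ this lattice is not rationally spanned by vectors of square at least $-M$. Step 1 applies to $X^{t/p}$, and density descends to $X$.

*Step 3: $\rho(X)\le4$.* Here $\dim V\ge b_2-3\ge5$, and in particular $\dim V>b_2/2$. The group $\mathrm{SO}^0(V)$ fixes $\sigma$. By Ratner's theorem [Ra] and [Sh, Proposition 3.2], the closure of $\Gamma\cdot\mathrm{SO}^0(V)$ is $\Gamma\cdot L$, where $L\supset \mathrm{SO}^0(V)$ is connected and its Lie algebra $\mathfrak l$ is defined over $\mathbb Q$. We use $L$ to find a limit of $X$ that has a suitable automorphism.

*A rational subspace.* Decomposing $\mathfrak{so}(\Lambda_{\mathbb R})=\bigwedge^2\Lambda_{\mathbb R}$ under $\mathrm{SO}^0(V)$ gives
$$\mathfrak l=\textstyle\bigwedge^2V\oplus(V\wedge V')\oplus\mathfrak c,\qquad V'\subset V^\perp,\quad\mathfrak c\subset\bigwedge^2V^\perp .$$
Taking brackets shows that $W=V\oplus V'$ is the smallest $\mathfrak l$-stable subspace containing $V$, and that $\bigwedge^2W\subset\mathfrak l$.

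Every Galois conjugate of $W_{\mathbb C}$ is $\mathfrak l$-stable and meets $V_{\mathbb C}$ nontrivially, by dimension. It therefore contains $V_{\mathbb C}$, hence $W_{\mathbb C}$. So $W$ is rational. The subgroup $L'\subset L$ generated by $\exp\bigwedge^2W$ fixes $W^\perp$ pointwise, and acts transitively on the subspaces of $W$ of signature $(1,2)$.

*A lattice without short vectors.* Let $W_1\subset W\cap\Lambda$ be a primitive complement to the radical. It is indefinite of rank at least five, so it contains a primitive isotropic vector $e$. Enlarge $M$ so that $M\ge|\operatorname{disc}W_1|$, and take an $M$-admissible prime $p$.

Choose $v\in e^\perp\cap W_1$, independent of $e$ modulo $p$, with $q(v)<0$ and $p\mid q(v)$. Then choose $x\in W_1$, orthogonal to $e$ and $v$ modulo $p$, such that $(x,e)\ne0$ and $q(x)$ is a nonzero square modulo $p$. In rank five this is possible because $W_1$ then has signature $(1,4)$, so its discriminant is positive and hence a square modulo $p$. In higher rank there is no obstruction.

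The saturation $N$ of $\langle e,v,x\rangle$ has signature $(1,2)$ and represents only squares modulo $p$. So it has no vector with square in $[-M,0)$.

*The limit manifold.* Choose $l\in L'$ with $N\subset lV$, and put $W_0=W\cap N^\perp$. Multiply $l$ on the left by a very general element of the group generated by $\exp\bigwedge^2W_0$. We claim that a manifold $X_0$ with period $l\sigma$ then has $\mathrm{NS}(X_0)=N$.

Let $y$ be a rational class orthogonal to $l\sigma$. By genericity, the whole $\bigwedge^2W_0$-module generated by $y$ is orthogonal to $l\sigma$. Suppose that $y\not\perp W_0$. Then this module contains the hyperplane $y^\perp\cap W_0$. That hyperplane contains a negative vector, because $W_0$ contains the negative definite space $lV\cap N^\perp$ of dimension at least two. A non-isotropic vector generates $W_0$, so $\sigma\perp W$. This contradicts $\rho(X)\le4$.

Hence $y\in N_{\mathbb Q}\oplus W^\perp$. Its second component is fixed by $L'$, so it lies in $\mathrm{NS}(X)_{\mathbb Q}\cap W^\perp\subset V\cap V^\perp=0$. This proves the claim.

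The Kähler cone of $X_0$ is thus its whole positive cone. Lemma 5.1(2) provides $g$, which is now a biregular automorphism of $X_0$. In particular, $g$ acts on the Kuranishi family of $X_0$.

*Conclusion.* Since $l\in L$, there are $\gamma_k\in\Gamma$ with $\gamma_k\sigma\to l\sigma$ and $\gamma_kV\to lV$. The Torelli theorem gives birational maps $\psi_k:X\dashrightarrow X_{t_k}$ to fibers of that Kuranishi family, with $t_k\to0$. They agree with $\gamma_k$ on transcendental classes [Ma, §3]. As $V\supset\mathrm{NS}(X)$, we get $\psi_{k*}V=\gamma_kV$.

Suppose density fails, and choose $U'\Subset U$ as in Lemma 5.2. Fix a Kähler form $\omega_0$ on $X_0$ with class in $N$, and fix $m$. The limits of $\gamma_kV$ and of $g^m_*\gamma_kV$ both contain $[\omega_0]$. So for large $k$, Lemma 5.2 applies to both $\psi_k$ and $g^m\circ\psi_k$, for suitable Kähler forms tending to $\omega_0$.

Thus $\|Dg^m\|\le A^2$ on a subset of $X_{t_k}$ of volume at least $\frac12\operatorname{vol}(U')$. Letting $k\to\infty$, we obtain the same statement on $X_0$. Since $A$ is independent of $m$, this contradicts $\|Dg^m\|\to\infty$ almost everywhere. ∎
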